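\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,tikz-cd}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\rat}{\dashrightarrow}
\newcommand{\ot}{\otimes}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\mult}{mult}

\begin{document}

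\title[Nowhere vanishing $1$-forms and the minimal model program]{Nowhere vanishing $1$-forms and good reduction along the minimal model program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the minimal model program never creates zeros of $1$-forms. This holds in all dimensions, for flips as well as Mori fibrations, and requires no good minimal model. It follows that the MRC fibration of any variety with a nowhere vanishing $1$-form factors into Mori fiber spaces on which the form has no zeros. We also show that a minimal family with smooth total space is smooth over its base as soon as a smooth family rationally dominates it. For birational maps we prove the last statement over every excellent discrete valuation ring, including those of mixed characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Holomorphic $1$-forms without zeros are rare. Popa and Schnell \cite{PS14} proved that varieties of general type have none, and Hao and Schreieder \cite{HS21} determined all projective $3$-folds that have one (see \cite{Pie25} for K\"ahler $3$-folds). The classification proceeds by running the minimal model program. It works because the list of extremal contractions of smooth $3$-folds shows that the form is still nowhere vanishing after each step.

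In higher dimensions there is no such list, and one must pass through flips. Nonvanishing obviously descends along a surjective morphism, but a flip is not a morphism, and resolving it can create zeros. Church \cite{Chu24} and Hao, Wang, and Zhang \cite{HWZ24} avoid the problem by applying \cite{PS14} to the Iitaka fibration. This describes the outcome of the program when that outcome is a good minimal model, but not the intermediate models or the Mori fiber spaces. The difficulty of transferring nonvanishing along a rational map is pointed out in \cite[\S5]{Chu24}. Partial results are due to Church \cite{Chu25} for $4$-folds, and to Du, Hao, Li, and Wang \cite{DHLW26}, who constrain the exceptional locus of the map to a good minimal model.

The principle of this paper is that \emph{a rational map which lowers the canonical class cannot create zeros}. We first apply it to the minimal model program. On a singular variety we use a strong notion of nonvanishing, which is tested on all quasi-\'etale covers (Definition~\ref{defn:zero}). At smooth points it is the usual one.

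\begin{Lthm}[= Theorem~\ref{thm:MMP}]\label{intro:MMP}
Let $X$ be a smooth projective variety with pointwise linearly independent $1$-forms $\omega_1,\dots,\omega_g$. Let $Y$ be obtained from $X$ by any finite sequence of divisorial contractions, flips, flops, and Mori fibrations. Then $\omega_1,\dots,\omega_g$ descend to pointwise linearly independent forms on $Y$.
\end{Lthm}

\begin{example}
The direction of a flip matters. Let $\CC^*$ act on $\CC^5$ with weight $1$ on $x_1,x_2$ and weight $-1$ on $y_1,y_2,y_3$. Then $\{y\neq0\}/\CC^*\rat\{x\neq0\}/\CC^*$ is the standard $4$-fold flip, which replaces $\PP^2$ by $\PP^1$. The form $d(x_1y_1+x_2y_2)$ has an isolated zero before the flip and none after it. So a flip can remove zeros, and its inverse can create them.
\end{example}

Iterating the program gives an unconditional structure theorem that includes the uniruled case.

\begin{Lthm}[= Theorem~\ref{thm:tower}]\label{intro:tower}
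Let $X$ be a smooth projective variety with pointwise linearly independent $1$-forms $\omega_1,\dots,\omega_g$. Then the MRC fibration of $X$ factors as
\[ X\rat Y_1\to T_1\rat Y_2\to T_2\rat\cdots\rat Y_k\to T_k\rat Y_{k+1}, \]
where the dashed arrows are birational, the $Y_i$ are $\Q$-factorial and terminal, each $Y_i\to T_i$ is a Mori fibration, and $\omega_1,\dots,\omega_g$ are pointwise linearly independent on every $Y_i$ and every $T_i$.
\end{Lthm}

If $Y_{k+1}$ has a good minimal model, then \cite[\S5]{Chu24} describes it birationally, and Theorem~\ref{intro:tower} adds information about the tower above it. We do not produce a smooth map from a model of $X$ to an abelian variety, so our results do not decide \cite[Conjecture~1.7]{HS21}.

A morphism to a smooth variety is smooth exactly when the differentials of local coordinates on the target stay pointwise linearly independent. Our arguments are local on the target, so they also apply to families.

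\begin{Lthm}[= Theorem~\ref{thm:families}]\label{intro:families}
Let $X\to S$ be a smooth projective morphism of smooth varieties. Let $Y$ be obtained from $X$ by divisorial contractions, flips, flops, and Mori fibrations over $S$. Then the smooth locus of $Y$ is smooth over $S$, and $Y\to S$ is analytically a product near every quotient singularity of $Y$.
\end{Lthm}

Where $K_Y$ is nef, any dominant rational map will do, whatever the dimension of its fibers.

\begin{Lthm}[= Theorem~\ref{thm:images}]\label{intro:images}
Let $X$ and $Y$ be projective over a smooth variety $S$, with $X$ smooth and $Y$ canonical, and let $X\rat Y$ be a dominant rational map over $S$.
\begin{enumerate}
\item If a $1$-form pulled back from $S$ has no zeros on $X$, then all its zeros on $Y$ lie in the non-nef locus of $K_Y$ over $S$.
\item If $X\to S$ is smooth, $Y$ is a smooth variety, and $K_Y$ is nef over $S$, then $Y\to S$ is smooth.
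\end{enumerate}
\end{Lthm}

Corr\^ea, Koll\'ar, Schreieder, and Wang \cite{CKSW26} constructed non-smooth morphisms of smooth projective varieties that are homotopy fiber bundles. So in Theorems~\ref{intro:families} and~\ref{intro:images} it would not be enough to show that the cohomology of the fibers is locally constant.

Finally, we prove an arithmetic version. It extends to all dimensions the fact that good reduction of a curve of positive genus can be read from its minimal regular model.

\begin{Lthm}[= Theorem~\ref{thm:mixed}]\label{intro:mixed}
Let $\Lambda$ be an excellent discrete valuation ring, for example $\mathbb{Z}_p$. Let $X$ and $Y$ be birational integral flat projective $\Lambda$-schemes, with $X$ smooth over $\Lambda$ and $Y$ regular. If $K_Y$ is nef over $\Lambda$, or more generally if $K_X\ge K_Y$, then $Y$ is smooth over $\Lambda$.
\end{Lthm}

The first four theorems rest on a division result (Proposition~\ref{prop:division}). The Koszul complex of a nowhere vanishing form is exact. Polyvector fields on $X$, of every degree, lift to a resolution with poles bounded by the relative canonical divisor. These poles are small enough for Grauert--Riemenschneider vanishing to carry the resulting identity down to $Y$. Complexes of forms twisted by $-K_X$ appear in the work of Viehweg and Zuo \cite{VZ01} and in \cite{PS14}. Pushing forward a Koszul complex by local vanishing is the method of the algebraic proof of Skoda's theorem, as in Ein and Lazarsfeld \cite{EL99}. The proof of Theorem~\ref{intro:mixed} is different, and is suggested by Kawamata's conjecture \cite{Kaw02} that $K_X\ge K_Y$ gives an embedding of derived categories. The special case of $K$-equivalent smooth varieties is also accessible to motivic integration, and we claim no novelty for it.

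\smallskip
\textbf{Conventions.} Outside \S\ref{section:mixed} the ground field is $\CC$, and varieties are irreducible and quasi-projective. The letter $S$ denotes a smooth variety. An \emph{$S$-variety} is a normal variety $Y$ with a projective morphism to $S$, not necessarily surjective, such that $K_Y$ is $\Q$-Cartier. The pullback of $\omega\in H^0(S,\Omega_S^1)$ to $Y$ is written $\omega|_Y$. Divisorial contractions, flips, and Mori fibrations are the $K$-negative extremal ones. They and flops are taken between $\Q$-factorial klt varieties, a class that they preserve \cite{KM98,Fuj99}.

Let $r:W\to Y$ be a dominant generically finite morphism of normal varieties with $K_Y$ $\Q$-Cartier. Its \emph{ramification divisor} $R_r=K_W-r^*K_Y$ is locally $\frac1m\divi(r^*\sigma)$, where $\sigma$ generates $\cO_Y(mK_Y)$. If $r':W\to Y'$ is another such morphism, then $R_{r'}-R_r$ is locally $\frac1m$ times the divisor of the rational function $r'^*\sigma'/r^*\sigma$. Hence this difference is $\Q$-Cartier, and it commutes with dominant generically finite pullback. For a birational map $Y\rat Y'$ we write $K_Y\ge K_{Y'}$ if $R_{r'}-R_r=r^*K_Y-r'^*K_{Y'}$ is effective on the normalized graph.

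\section{Division of Nowhere Vanishing Forms}\label{section:division}

In this section we give a criterion for a rational map $X\rat Y$ to preserve nonvanishing (Theorem~\ref{thm:criterion}). We first say what a zero on a singular variety is. Write $\Omega_Y^{[1]}$ for the reflexive hull of $\Omega^1_Y$. A \emph{quasi-\'etale neighborhood} of a point $y$ of a normal variety $Y$ is a quasi-finite dominant morphism $(U,u)\to(Y,y)$, with $U$ normal, that is \'etale in codimension one.

\begin{defn}\label{defn:zero}
A section of $\Omega^{[1]}_Y$ \emph{vanishes at $y$} if its pullback to some quasi-\'etale neighborhood $(U,u)$ of $y$ lies in $\mathfrak m_u\cdot\Omega^{[1]}_{U,u}$. Forms $\omega_1,\dots,\omega_g$ are \emph{pointwise linearly independent} if no nontrivial $\CC$-linear combination of them vanishes at any point.
\end{defn}

At a smooth point this is the usual notion, by purity of the branch locus. At any point, a K\"ahler differential that does not vanish in this sense is nonzero in the Zariski cotangent space.

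\begin{defn}\label{defn:decreasing}
Let $\varphi:X\rat Y$ be a dominant rational map of $S$-varieties with $X$ smooth. A \emph{roof} is a smooth $S$-variety $\Gamma$ with a generically finite surjection $p:\Gamma\to X$ such that $q=\varphi\circ p$ is a morphism. A \emph{good multisection at $y\in Y$} is a smooth closed subvariety $W\subset\Gamma$, not contained in $R_p$, such that $r=q|_W$ is generically finite and surjective and
\[ R_p|_W\le R_r \]
over a neighborhood of $y$.
\begin{center}
\begin{tikzcd}
& \Gamma \arrow[ld,"p"'] \arrow[rd,"q"'] & W \arrow[l,hook'] \arrow[d,"r"] \\
X \arrow[rr,dashed,"\varphi"'] & & Y
\end{tikzcd}
\end{center}
We call $\varphi$ \emph{$K$-decreasing at $y$} if every roof is dominated, through a morphism over $X$, by a roof with a good multisection at $y$.
\end{defn}

For example, a birational map with $K_X\ge K_Y$ is $K$-decreasing everywhere, with $W=\Gamma$.

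\begin{theorem}\label{thm:criterion}
Suppose that $\varphi:X\rat Y$ is $K$-decreasing at $y$ and that $Y$ is klt at $y$. Let $\omega\in H^0(S,\Omega^1_S)$. If $\omega|_X$ has no zeros, then $\omega|_Y$ does not vanish at $y$.
\end{theorem}

\subsection{Koszul Complexes on a Roof}

For a vector bundle $E$ and a map $e:E\to\cO$, let
\[ \Kos(E,e)=\Big[\cdots\to\textstyle\bigwedge^2E\to E\to\cO\Big] \]
be the Koszul complex, with $\cO$ in degree $0$. It is exact where $e$ is surjective. A bundle map $E\to E'$ compatible with the maps to $\cO$ induces a chain map that is the identity in degree $0$.

\begin{lemma}\label{lemma:adjugate}
Let $p:\Gamma\to X$ be a dominant generically finite morphism of smooth varieties and let $\omega\in H^0(X,\Omega^1_X)$. There is a chain map
\[ p^*\Kos(T_X,\omega)\to\Kos(T_\Gamma,p^*\omega)\ot\cO_\Gamma(R_p) \]
which in degree $0$ is the canonical section of $\cO_\Gamma(R_p)$.
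\end{lemma}

\begin{proof}
The differential $dp:T_\Gamma\to p^*T_X$ induces a chain map $\Kos(T_\Gamma,p^*\omega)\to p^*\Kos(T_X,\omega)$, which is invertible away from $R_p$. Multiply its inverse by $\det(dp)$, the canonical section of $\cO_\Gamma(R_p)$. By Jacobi's identity, every minor of $(dp)^{-1}$ is, up to sign, a complementary minor of $dp$ divided by $\det(dp)$. So the product is regular on all of $\Gamma$ in every degree. It commutes with the differentials because it does so on a dense open set.
\end{proof}

\begin{prop}\label{prop:division}
Let $p:\Gamma\to X$ be a dominant generically finite morphism of smooth varieties, and let $\omega\in H^0(X,\Omega^1_X)$ have no zeros. Let $q:\Gamma\to U$ be a morphism to a normal affine variety with $K_U\sim0$. Suppose that $W\subset\Gamma$ is a smooth closed subvariety, not contained in $R_p$, such that $r=q|_W$ is projective, surjective, and generically finite, and $R_p|_W\le R_r$. If
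\[ p^*\omega=\sum_{i=1}^N(q^*a_i)\,\eta_i,\qquad a_i\in\cO(U),\quad\eta_i\in H^0(\Gamma,\Omega^1_\Gamma), \]
then $a_1,\dots,a_N$ have no common zero on $U$.
\end{prop}

\begin{proof}
The map $p^*\omega:T_\Gamma\to\cO_\Gamma$ is the composite of $(\eta_i):T_\Gamma\to\cO_\Gamma^N$ and $(q^*a_i):\cO_\Gamma^N\to\cO_\Gamma$. This gives a chain map $\Kos(T_\Gamma,p^*\omega)\to q^*\Kos(\cO_U^N,a)$. Combine it with Lemma~\ref{lemma:adjugate}, restrict to $W$, and use the inclusion $\cO_W(R_p|_W)\subset\cO_W(R_r)$. We obtain chain maps
\[ \cO_W\to p^*\Kos(T_X,\omega)|_W\to C:=r^*\Kos(\cO_U^N,a)\ot\cO_W(R_r), \]
where the first is the inclusion of the term of degree $0$. Their composite is the canonical section $s$ of $\cO_W(R_r)$. The middle complex is exact because $\omega$ has no zeros. Hence the class of $s$ in the hypercohomology group $\mathbb H^0(W,C)$ is zero.

Let $\sigma$ generate $\cO_U(K_U)$. It identifies $\cO_W(R_r)$ with $\cO_W(K_W)$ and $s$ with $r^*\sigma$. Apply Grauert--Riemenschneider vanishing to the birational part of the Stein factorization of $r$. Since $U$ is affine, it gives $H^j(W,\cO_W(K_W))=0$ for $j>0$. Every term of $C$ is a direct sum of copies of $\cO_W(K_W)$, so
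\[ \mathbb H^0(W,C)=H^0(W,\cO_W(K_W))\Big/\sum_ia_i\,H^0(W,\cO_W(K_W)). \]
Therefore $r^*\sigma=\sum_i(r^*a_i)\tau_i$ for some regular top forms $\tau_i$ on $W$.

The map $r$ is finite over the complement of a subset of codimension at least two in $U$. So the trace of $\tau_i$ is a section of the reflexive sheaf $\cO_U(K_U)$, say $\Tr\tau_i=b_i\sigma$ with $b_i\in\cO(U)$. Taking traces gives $\deg r=\sum_ia_ib_i$.
\end{proof}

We now deduce the criterion.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Suppose that $\omega|_Y$ vanishes at $y$, and let $(U,u)$ be a quasi-\'etale neighborhood that shows this. The condition persists on any further quasi-\'etale neighborhood. So after passing to an index one cover and shrinking, we may assume that $U$ is affine and klt with $K_U\sim0$ \cite[5.19, 5.20]{KM98}, and that
\[ \omega|_U=\sum_ia_i\theta_i,\qquad a_i\in\cO(U),\quad a_i(u)=0,\quad\theta_i\in H^0(U,\Omega_U^{[1]}). \]

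Let $\bar Y$ be the normalization of $Y$ in $\CC(U)$. By Zariski's main theorem, $U$ is open in $\bar Y$. Choose a roof $\Gamma$ whose function field is a compositum of $\CC(X)$ and $\CC(U)$ over $\CC(Y)$. Then replace it by a dominating roof that has a good multisection $W$ at $y$. Since $\Gamma$ is normal, $q$ factors through a surjection $\bar q:\Gamma\to\bar Y$. Its restriction $\bar r$ to $W$ is projective, surjective, and generically finite. Over $U$ we have $R_{\bar r}=R_r$, because $U\to Y$ is \'etale in codimension one. After shrinking $U$ around $u$, we thus have $R_p|_W\le R_{\bar r}$ over all of $U$.

Reflexive forms on a klt variety extend to regular forms on a resolution \cite[Theorem~1.4]{GKKP11}. The dominant rational map from $\bar q^{-1}(U)$ to a resolution of $U$ is defined in codimension one. Hence the $\theta_i$ pull back to regular forms $\eta_i$ on $\bar q^{-1}(U)$. Proposition~\ref{prop:division}, applied to $\bar q^{-1}(U)\to U$, says that the $a_i$ have no common zero. This contradicts $a_i(u)=0$.
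\end{proof}

\section{Application to the Minimal Model Program}\label{section:MMP}

We now construct good multisections. The conclusion of Theorem~\ref{thm:criterion} is local on $S$, so in this section we take $S$ to be affine.

\begin{defn}\label{defn:step}
A rational map $Y\rat Y'$ of $S$-varieties is a \emph{descending step} if it is
\begin{enumerate}
\item[(a)] birational with $K_Y\ge K_{Y'}$, or
\item[(b)] a surjective morphism that sends no prime divisor to a subset of codimension $\ge2$.
\end{enumerate}
\end{defn}

This definition makes sense over any $S$ and is stable under shrinking $S$. The next lemma also holds over any $S$.

\begin{lemma}\label{lemma:steps}
Divisorial contractions, flips, flops, and Mori fibrations are descending steps. So is the inverse of a terminalization of a klt variety.
\end{lemma}

\begin{proof}
The first three are of type (a) by \cite[Lemma~3.38]{KM98}. A terminalization $\mu:Y'\to Y$ satisfies $K_{Y'}+\Delta=\mu^*K_Y$ with $\Delta\ge0$, so its inverse is also of type (a).

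Let $\pi:Y\to Y'$ be a Mori fibration and $D$ a prime divisor with $\pi(D)\ne Y'$. Then $D$ is $\Q$-Cartier and misses a general fiber, so it has degree zero on the contracted ray. By the contraction theorem, $\cO_Y(mD)$ is pulled back from $Y'$ for some $m>0$. Its canonical section descends because $\pi_*\cO_Y=\cO_{Y'}$. Hence $\pi(D)$ is a divisor, and $\pi$ is of type (b).
\end{proof}

\begin{lemma}\label{lemma:cut}
Let $\pi:Y\to Y'$ be of type (b), with $\dim Y'>0$ and $d=\dim Y-\dim Y'>0$. Embed $Y$ in a projective space, and let $H\subset Y$ be cut out by a general hypersurface of degree $e\ge\dim Y'$. Then $H$ is an $S$-variety and $\pi|_H:H\to Y'$ is of type (b).
\end{lemma}

\begin{proof}
Since $\dim Y\ge2$, Bertini's theorems show that $H$ is irreducible and normal, and $K_H=(K_Y+H)|_H$ is $\Q$-Cartier. The fibers of $\pi$ are projective of positive dimension, so $\pi|_H$ is surjective.

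Let $J\subset Y'$ be the closed set over which the fiber dimension exceeds $d$. It has codimension at least two because $Y$ is irreducible. By (b), $\pi^{-1}(J)$ has codimension at least two in $Y$. Hence $H\cap\pi^{-1}(J)$ has codimension at least two in $H$.

Containing a given variety of positive dimension imposes at least $e+1>\dim Y'$ linear conditions on hypersurfaces of degree $e$. By a dimension count, a general $H$ contains no component of any fiber over $Y'\smallsetminus J$. So the fibers of $\pi|_H$ over this set have dimension $d-1$. A prime divisor $D\subset H$ is not contained in $\pi^{-1}(J)$, and therefore
\[ \dim\pi(D)\ge\dim D-(d-1)=\dim Y'-1.\qedhere \]
\end{proof}

\begin{prop}\label{prop:steps}
Let $X=Y_0\rat Y_1\rat\cdots\rat Y_k=Y$ be descending steps, with $X$ smooth and $\dim Y>0$. Then $X\rat Y$ is $K$-decreasing at every point of $Y$.
\end{prop}

\begin{proof}
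Any roof is dominated by a roof $p:\Gamma\to X$ on which all the maps $q_i:\Gamma\rat Y_i$ are morphisms. Fix such a roof. Let $W\subset\Gamma$ be a smooth closed subvariety not contained in $R_p$. Call a morphism $r:W\to T$ to an $S$-variety \emph{good} if it is generically finite and surjective and $R_p|_W\le R_r$. The map $q_0=p$ is good with $W=\Gamma$. We show that if $q_i$ is good on some $W$, then $q_{i+1}$ is good on some subvariety of $W$.

Suppose that the step is of type (a), and put $r=q_i|_W$ and $r'=q_{i+1}|_W$. As $W$ is normal and dominates $Y_i$, both maps factor through the normalized graph of the step. So $R_{r'}-R_r$ is the pullback of an effective $\Q$-Cartier divisor, and $r'$ is good.

For type (b) we prove the following by induction on $d=\dim T-\dim Y_{i+1}$: if $r:W\to T$ is good and $\pi:T\to Y_{i+1}$ is of type (b), then $\pi\circ r$ is good on some subvariety of $W$.

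If $d=0$, the generic point of every prime divisor of $T$ maps to the smooth locus of $Y_{i+1}$. So the $\Q$-Cartier divisor $R_\pi$ is effective, and $R_{\pi\circ r}=R_r+r^*R_\pi\ge R_r$.

If $d>0$, choose $H\subset T$ as in Lemma~\ref{lemma:cut} and set $W'=r^{-1}(H)$. By Bertini's theorems, $W'$ is smooth and irreducible, lies in neither $R_p$ nor the support of $R_r$, and is generically finite over $H$. Let $r':W'\to H$ be the restriction of $r$. Since $W'=r^*H$ and residues commute with pullback, adjunction gives
\[ R_{r'}=R_r|_{W'}\ge R_p|_{W'}. \]
Thus $r'$ is good, and we apply the induction hypothesis to $r'$ and $\pi|_H$.
\end{proof}

Next we treat arbitrary rational maps. Fix an ample divisor $A$ on $Y$. A point $y$ lies outside the \emph{non-nef locus} of $K_Y$ over $S$ if, for every rational $\varepsilon>0$, some multiple of $K_Y+\varepsilon A$ is generated over $S$ at $y$. This locus is empty when $K_Y$ is nef over $S$.

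\begin{prop}\label{prop:nef}
Let $\varphi:X\rat Y$ be a dominant rational map of $S$-varieties, with $X$ smooth and $Y$ canonical of positive dimension. Then $\varphi$ is $K$-decreasing at every point $y$ outside the non-nef locus of $K_Y$ over $S$.
\end{prop}

\begin{proof}
Let $\Gamma$ be a roof. Let $X'\subset X$ be a general complete intersection of very ample divisors with $\dim X'=\dim Y$, and put $W=p^{-1}(X')$. By Bertini's theorems $W$ is smooth and irreducible, and it is not contained in $R_p$. The map $p$ is generically finite on each component of a general fiber of $q$, so $W$ meets that fiber. Hence $r=q|_W$ is surjective and generically finite. By adjunction, $p'=p|_W:W\to X'$ satisfies $R_{p'}=R_p|_W$.

Let $G$ be the normalized graph of $\varphi|_{X'}$, with projections $\mu:G\to X'$ and $\psi:G\to Y$. Put
\[ B=R_\psi-R_\mu\sim_\Q\mu^*K_{X'}-\psi^*K_Y. \]
Then $R_r-R_{p'}$ is the pullback of $B$ to $W$, so it suffices to show that $B$ is effective over a neighborhood of $y$. Since $Y$ is canonical, $R_\psi\ge0$. Since $R_\mu$ is $\mu$-exceptional, it follows that $\mu_*B\ge0$.

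As $S$ is affine, there are effective divisors $D_\varepsilon\sim_\Q K_Y+\varepsilon A$ that miss $y$. Let $E=\mu^*\mu_*\psi^*A-\psi^*A$, which is $\mu$-exceptional. Then
\[ B+\psi^*D_\varepsilon+\varepsilon E\sim_\Q\mu^*(K_{X'}+\varepsilon\mu_*\psi^*A). \]
A divisor that is $\Q$-linearly equivalent to a pullback under the birational morphism $\mu$ is the pullback of its own pushforward. Therefore
\[ B+\psi^*D_\varepsilon+\varepsilon E=\mu^*\mu_*(B+\psi^*D_\varepsilon)\ge0. \]
Let $F\subset G$ be a prime divisor with $y\in\psi(F)$. It does not occur in $\psi^*D_\varepsilon$, so $\mult_FB\ge-\varepsilon\mult_FE$. Letting $\varepsilon\to0$ gives $\mult_FB\ge0$. Thus the finitely many components of $B$ with negative coefficient have closed images that miss $y$.
\end{proof}

\section{Proofs of the Main Results}

Combining the last two sections gives the following general statement.

\begin{theorem}\label{thm:general}
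Let $X\rat Y$ be a composite of descending steps over a smooth variety $S$, with $X$ smooth. Let $\omega\in H^0(S,\Omega_S^1)$. If $\omega|_X$ has no zeros, then $\omega|_Y$ does not vanish at any klt point of $Y$.
\end{theorem}

\begin{proof}
Replace $S$ by an affine neighborhood of the image of the given point. We have $\dim Y>0$, since otherwise $\omega|_X=0$. Now apply Proposition~\ref{prop:steps} and Theorem~\ref{thm:criterion}.
\end{proof}

\subsection{Forms on Projective Varieties}

\begin{theorem}\label{thm:MMP}
Let $X$ be a smooth projective variety with pointwise linearly independent $1$-forms $\omega_1,\dots,\omega_g$. Let $Y$ be obtained from $X$ by a finite sequence of divisorial contractions, flips, flops, Mori fibrations, and passages to $\Q$-factorial terminalizations. Then $\omega_1,\dots,\omega_g$ descend to pointwise linearly independent forms on $Y$.
\end{theorem}

\begin{proof}
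The forms are pulled back from $S=\Alb_X$. We check that the whole sequence lies over $S$. A rational map from a projective klt variety to an abelian variety is a morphism \cite{HM07}, which takes care of the birational steps. The general fiber of a Mori fibration is rationally connected \cite{Zha06}, so it maps to a point of $S$. The map to $S$ therefore factors rationally through the base of the fibration. That base is klt, so the factorization is a morphism. Now apply Lemma~\ref{lemma:steps} and Theorem~\ref{thm:general} to each nontrivial linear combination of the $\omega_i$.
\end{proof}

\begin{theorem}\label{thm:tower}
Let $X$ and $\omega_1,\dots,\omega_g$ be as in Theorem~\ref{thm:MMP}. The MRC fibration of $X$ factors as
\[ X\rat Y_1\to T_1\rat\cdots\rat Y_k\to T_k\rat Y_{k+1}, \]
with birational dashed arrows, $\Q$-factorial terminal $Y_i$, and Mori fibrations $Y_i\to T_i$. The forms are pointwise linearly independent on every $Y_i$ and $T_i$.
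\end{theorem}

\begin{proof}
Set $T_0=X$. Given the klt variety $T_i$, take a $\Q$-factorial terminalization \cite[Corollary~1.4.3]{BCHM10}. If its canonical divisor is pseudoeffective, call it $Y_{i+1}$ and stop. Otherwise some minimal model program on it ends with a Mori fibration $Y_{i+1}\to T_{i+1}$ \cite[Corollary~1.3.3]{BCHM10}. The dimension drops each time, so the process stops.

The last variety is terminal with pseudoeffective canonical divisor, so it is not uniruled. The general fiber of $X\rat Y_{k+1}$ is rationally connected by \cite{Zha06} and \cite{GHS03}. Hence this map is the MRC fibration. The assertion about forms is Theorem~\ref{thm:MMP}.
\end{proof}

\subsection{Smooth Families}

\begin{theorem}\label{thm:families}
Let $X\to S$ be a smooth projective morphism of smooth varieties, and let $X\rat Y$ be a composite of descending steps over $S$. Then $Y\to S$ is smooth at every smooth point of $Y$. Near a quotient singularity, $Y$ is analytically isomorphic over $S$ to $(\CC^k/G)\times S$ for a finite group $G\subset\mathrm{GL}_k(\CC)$.
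\end{theorem}

\begin{proof}
Let $y$ be a quotient singularity of $Y$, possibly a smooth point. In particular $Y$ is klt at $y$. Shrink $S$ so that it has \'etale coordinates $t_1,\dots,t_g$ centered at the image of $y$. The forms $dt_i$ are pointwise linearly independent on $X$.

By Artin approximation, $y$ has a smooth quasi-\'etale neighborhood $(V,v)$ with an action of a finite group $G$ fixing $v$, such that $V/G\to Y$ is \'etale. By Theorem~\ref{thm:general}, the $dt_i$ are linearly independent at $v$. Choose a $G$-stable complement to their span in $\mathfrak m_v/\mathfrak m_v^2$, and lift it equivariantly to $\mathfrak m_v$. A basis of this lift, together with the invariant functions $t_i$, is a system of coordinates on $V$ at $v$. Taking the quotient by $G$ gives the product decomposition. At a smooth point we take $G$ trivial.
\end{proof}

\begin{remark}
The product decomposition does not extend to all singularities. Take a smooth projective one-parameter family of minimal surfaces of general type in which only the central fiber contains a $(-2)$-curve. The map to the relative canonical model is a descending step, but only the central fiber of that model is singular. The basic local equation is $uv=z^2-t^2$. Here $dt$ does not vanish at the origin, as Theorem~\ref{thm:general} requires.
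\end{remark}

\subsection{Rational Images}

\begin{theorem}\label{thm:images}
Let $X\rat Y$ be a dominant rational map of $S$-varieties, with $X$ smooth and $Y$ canonical.
\begin{enumerate}
\item If $\omega\in H^0(S,\Omega_S^1)$ and $\omega|_X$ has no zeros, then all zeros of $\omega|_Y$ lie in the non-nef locus of $K_Y$ over $S$.
\item If $X\to S$ is smooth, $Y$ is a smooth variety, and $K_Y$ is nef over $S$, then $Y\to S$ is smooth.
\end{enumerate}
\end{theorem}

\begin{proof}
Both statements are local on $S$, so we take $S$ affine. In (1) the hypothesis forces $\dim Y>0$, and we apply Proposition~\ref{prop:nef} and Theorem~\ref{thm:criterion}. For (2), apply (1) to every nontrivial linear combination of the differentials of \'etale coordinates on $S$.
\end{proof}

When $X$ and $Y$ are smooth and projective we may take $S=\Alb_Y$, so (1) applies to every holomorphic $1$-form on $Y$.

\section{Extension to Mixed Characteristic}\label{section:mixed}

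Over $\mathbb Z_p$ there is no form $dp$ from which to build a Koszul complex, and resolution of singularities is unavailable. We use instead that a flat morphism is smooth when its diagonal is a perfect complex. The inequality $K_X\ge K_Y$ will make the diagonal of $Y$ a direct summand of a convolution of two perfect kernels on $X\times Y$.

Let $\Lambda$ be an excellent discrete valuation ring. In this section products are taken over $\Lambda$, and pullbacks, pushforwards, tensor products, and duals are derived. Let $X$ and $Y$ be regular integral schemes, flat and projective over $\Lambda$ of relative dimension $d$. They are local complete intersections over $\Lambda$, so their relative dualizing sheaves $\omega_X$ and $\omega_Y$ are line bundles. Fix a birational map $X\rat Y$ over $\Lambda$, and let $\Gamma$ be its normalized graph, with projections $p$ and $q$. The identification of $\omega_X$ with $\omega_Y$ on a common open set defines a Cartier divisor
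\[ B=p^*K_X-q^*K_Y,\qquad\cO_\Gamma(B)=p^*\omega_X\ot q^*\omega_Y^{-1}. \]
As before, $K_X\ge K_Y$ means that $B\ge0$.

We need two standard facts about excellent schemes. First, every exceptional divisor over a regular scheme has positive discrepancy \cite[\S2.1]{Kol13}. Second, the negativity lemma holds: if $p$ is a projective birational morphism of normal schemes, $-B$ is $p$-nef, and $p_*B\ge0$, then $B\ge0$ \cite[\S2]{BMP+23}.

\begin{lemma}\label{lemma:contraction}
If $K_Y$ is nef over $\Lambda$, then $K_X\ge K_Y$. If $K_X\ge K_Y$, then $Y\rat X$ is an open immersion on an open set $V\subset Y$ whose complement has codimension at least two.
\end{lemma}

\begin{proof}
The coefficient of a prime divisor $F\subset\Gamma$ in $B$ is $a(F,Y)-a(F,X)$, where $a$ denotes the discrepancy. If $F$ is not $p$-exceptional, this equals $a(F,Y)\ge0$. So $p_*B\ge0$, and the first claim follows from the negativity lemma.

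If $F$ is $p$-exceptional but not $q$-exceptional, then its coefficient is $-a(F,X)<0$. So when $B\ge0$, every prime divisor of $Y$ is also a divisor on $X$. The map $Y\rat X$ is then a local isomorphism at every point of codimension one.
\end{proof}

\begin{theorem}\label{thm:mixed}
If $X$ is smooth over $\Lambda$ and $K_X\ge K_Y$, then $Y$ is smooth over $\Lambda$. This applies in particular when $K_Y$ is nef over $\Lambda$.
\end{theorem}

\begin{proof}
Let $\nu:\Gamma\to X\times Y$ be the natural finite morphism and $\pr:X\times Y\to Y$ the projection. The scheme $X\times Y$ is smooth over $Y$, so it is regular. Hence
\[ \cK=\nu_*\cO_\Gamma\qquad\text{and}\qquad\cK'=\cK^\vee\ot\omega_Y[d] \]
are perfect complexes on $X\times Y$. (We omit pullbacks of $\omega_X$ and $\omega_Y$ from the notation.) Since $\pr^!\cO_Y=\omega_X[d]$, duality for $\nu$ gives $\nu_*q^!\cO_Y=\cK^\vee\ot\omega_X[d]$. Therefore
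\begin{equation}\label{eq:dual}
\cK'=\nu_*\big(q^!\cO_Y\ot\cO_\Gamma(-B)\big).
\end{equation}
Let $\pi_1,\pi_2:X\times Y\times Y\to X\times Y$ and $\pi:X\times Y\times Y\to Y\times Y$ be the projections, and set
\[ \cQ=\pi_*(\pi_1^*\cK\ot\pi_2^*\cK'). \]
This complex is perfect because $\pi$ is smooth and proper. Let $\delta:Y\to Y\times Y$ be the diagonal. As $\pi$ is flat, base change gives $\delta^*\cQ=\pr_*(\cK\ot\cK')$. We will construct maps
\[ \delta_*\cO_Y\xrightarrow{\ \alpha\ }\cQ\xrightarrow{\ \beta\ }\delta_*\cO_Y \]
whose composite is invertible.

To define $\alpha$, note that $\delta$ is a section of a projection $Y\times Y\to Y$ whose relative dualizing complex is the pullback of $\omega_Y[d]$. So $\delta^!\cO_{Y\times Y}=\omega_Y^{-1}[-d]$. Since $\cQ$ is perfect,
\begin{equation}\label{eq:shriek}
\delta^!\cQ=\delta^*\cQ\ot\omega_Y^{-1}[-d]=\pr_*(\cK\ot\cK^\vee)=\pr_*R\sHom(\cK,\cK).
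\end{equation}
The identity of $\cK$ gives a map $\cO_Y\to\delta^!\cQ$. Let $\alpha$ be its adjoint.

Let $\beta$ be the adjoint of the composite
\[ \delta^*\cQ=\pr_*(\cK\ot\cK')\to\pr_*\cK'=q_*\big(q^!\cO_Y\ot\cO_\Gamma(-B)\big)\to q_*q^!\cO_Y\to\cO_Y. \]
The first arrow is the action of $\nu_*\cO_\Gamma$ on the pushforward \eqref{eq:dual}. The second comes from $\cO_\Gamma(-B)\subset\cO_\Gamma$, and it uses $K_X\ge K_Y$. The third is the trace.

Now restrict to $V\times V$, with $V$ as in Lemma~\ref{lemma:contraction}. Over $V$ the map $q$ is an isomorphism and $B=0$. So on $X\times V$ both $\cK$ and $\cK'$ are the structure sheaf of the graph of the open immersion $V\to X$. The two pullbacks of this graph to $X\times V\times V$ meet transversally along a copy of $V$. Hence $\cQ|_{V\times V}\cong\delta_*\cO_V$, and $\beta$ restricts to an isomorphism. Taking cohomology sheaves of degree $0$ in \eqref{eq:shriek} shows that $\sHom(\delta_*\cO_V,\cQ|_{V\times V})$ is a free $\cO_V$-module with generator $\alpha$. So $\alpha$ also restricts to an isomorphism.

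Thus $\beta\circ\alpha\in\operatorname{End}(\delta_*\cO_Y)=H^0(Y,\cO_Y)$ has no zeros on $V$. The complement of $V$ has codimension at least two, so $\beta\circ\alpha$ is a unit. It follows that $\delta_*\cO_Y$ is a direct summand of $\cQ$, and hence is perfect.

Finally, let $\bar Y$ be a geometric fiber of $Y$ over $\Lambda$, and let $y\in\bar Y$ be a closed point. The sheaf $\delta_*\cO_Y$ is flat over the second factor of $Y\times Y$, and $Y$ is flat over $\Lambda$. So the derived restriction of $\delta_*\cO_Y$ to $\bar Y\times\{y\}$ is the skyscraper sheaf at $y$. This sheaf is therefore perfect, and $\bar Y$ is regular at $y$ by the Auslander--Buchsbaum--Serre theorem. So $Y$ is flat over $\Lambda$ with regular geometric fibers, which means that it is smooth.
\end{proof}

\end{document}
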